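\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathfrak{R}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A sharp threshold for doubling of balls]{A sharp threshold for doubling of balls in finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that in a finitely generated group the ball of radius $\alpha n$ is at most $K$ times as large as the ball of radius $n$, for a single large $n$. Tessera and Tointon showed that for $\alpha=2$ this forces the smaller ball to have bounded tripling, and conjectured the same for every $\alpha>1$. We show that it holds precisely when $\alpha\geq 3/2$. For $\alpha<5/4$ the group may even have exponential growth. Our counterexamples have a bounded number of generators.
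\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a finite symmetric generating set of a group $G$, containing the identity, and let $B_r=S^r$ be the ball of radius $r$. For $\alpha>1$ consider the ratio
\begin{align*}
  \cR_\alpha(n)=\frac{|B_{\lceil\alpha n\rceil}|}{|B_n|}.
\end{align*}
Finitary forms of Gromov's theorem \cite{gromov} draw global conclusions from a bound on such a ratio at one scale. A bound on the tripling $\cR_3(n)$ makes $B_{2n}$ an approximate group, and if $n$ is large enough then $G$ is virtually nilpotent, by the theorem of Breuillard, Green and Tao \cite{bgt}. How short can the range of radii in the hypothesis be? We call $\alpha$ \emph{sufficient} if for every $K$ there are $n_0$ and $K'$ such that, for all $(G,S)$ and all $n\geq n_0$,
\begin{align*}
  \cR_\alpha(n)\leq K \quad\Longrightarrow\quad \cR_3(n)\leq K'.
\end{align*}

Breuillard and Tointon \cite{bt} obtained bounded tripling from the hypothesis $|B_{2n+1}|\leq K|B_n|$, and Tessera and Tointon \cite{tt} proved that $\alpha=2$ is sufficient. It has been conjectured that $2$ can be replaced by any $\alpha>1$; see \cite[Remark 2.5]{bt} and \cite[Conjecture 1.5]{tt}. Among abelian groups this follows from Pl\"unnecke's inequality. Blachar \cite{blachar} recently proved an analogue for the entropy of random walks, for all $\alpha>1$, and noted that the problem for balls remained open.

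In this note we determine the sufficient values of $\alpha$. Our first result lowers $2$ to $3/2$.

\begin{maintheorem}\label{thm:positive}
There is an absolute constant $C$ such that if $K\geq 2$, $n\geq K^C$ and $\cR_{3/2}(n)\leq K$, then
\begin{align*}
  \cR_3(n)\leq \exp(K^C).
\end{align*}
If moreover $n$ is large enough in terms of $K$, then $G$ has a finite-by-nilpotent subgroup whose index is bounded in terms of $K$. In particular, $G$ is then virtually nilpotent.
\end{maintheorem}

The proof uses the idea behind the quantitative Neumann lemma of Gorokhovsky, Matte Bon and Tamuz \cite{gmt}: a coset of infinite index carries only a small part of a ball, because its Schreier graph is connected. In the counting form of their argument \cite[\S 3.3]{gmt}, a piece of the ball that lies in one coset is moved along a path, and its translates are disjoint subsets of a larger ball. We apply this to a piece that lies in a translate of an approximate subgroup. Such a piece is provided by the Balog--Szemer\'edi--Gowers theorem, which is used for a similar purpose in \cite{blachar}. The number $3/2$ comes from cutting a geodesic at its midpoint.

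The next result shows that $3/2$ cannot be lowered, and so the conjecture is false. It remains false if $n_0$ and $K'$ are allowed to depend on $|S|$.

\begin{maintheorem}\label{thm:sharp}
For every $1<\alpha<3/2$ there is a constant $K$ such that, for infinitely many $n$, there is a pair $(G,S)$ with
\begin{align*}
  |S|\leq K,\qquad \cR_\alpha(n)\leq K,\qquad \cR_2(n)\geq e^{n/K}.
\end{align*}
\end{maintheorem}

Thus $\alpha$ is sufficient if and only if $\alpha\geq 3/2$. The groups that we construct for Theorem~\ref{thm:sharp} are virtually cyclic, so one might hope that the algebraic conclusion of Theorem~\ref{thm:positive} still holds for all $\alpha>1$. Our third result rules this out.

\begin{maintheorem}\label{thm:exp}
For $1<\alpha<5/4$, the groups in Theorem~\ref{thm:sharp} can be chosen to surject onto the lamplighter group $(\Z/2\Z)\wr\Z$, and hence to have exponential growth.
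\end{maintheorem}

Both theorems come from one construction. Balls in a lamplighter group keep growing because spare steps can be used to switch more lamps. We extend such a group by a large finite group $V$. A ball in the extension contains the whole fiber over a point if some short path to that point passes a family of tests. Each class of failed tests confines the fiber to a union of few subgroups of large index in $V$, which is small by the union bound. Passing the tests takes a long time and essentially forces a stretch of lamps to take prescribed values, and the remaining steps are too few to reach that stretch.

\subsection{Open questions}
For the weaker conclusion of virtual nilpotence, our results place the threshold between $5/4$ and $3/2$ but do not determine it.

\begin{question}
Let $5/4\leq\alpha<3/2$. If $\cR_\alpha(n)\leq K$ for some $n$ that is large in terms of $K$ and $\alpha$, must $G$ be virtually nilpotent?
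\end{question}

Our examples depend on the radius $n$. We do not know whether a single group can behave in this way at infinitely many scales.

\begin{question}
Is there a finitely generated group that is not virtually nilpotent and has $\liminf_n\cR_\alpha(n)<\infty$ for some $\alpha>1$?
\end{question}

Since $|B_n|^{1/n}$ converges, such a group would have intermediate growth.

\section{Preliminaries}

All intervals below are intervals of integers.

\subsection{Approximate groups}
An \emph{$M$-approximate group} is a finite symmetric set $P\ni e$ such that $P^2$ is covered by at most $M$ left translates of $P$. It satisfies $|P^i|\leq M^{i-1}|P|$. The \emph{energy} $E(A,B)$ of two finite subsets of a group is the number of solutions of $ab=a'b'$ with $a,a'\in A$ and $b,b'\in B$.

We use two results from the literature. The first is Tao's non-commutative version of the Balog--Szemer\'edi--Gowers theorem.

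\begin{theorem}[{\cite[Theorems 4.6 and 5.2]{tao}}]\label{thm:bsg}
There is an absolute constant $C_0$ with the following property. Let $Q\geq 2$, and let $A,B$ be finite non-empty subsets of a group with $E(A,B)\geq (|A||B|)^{3/2}/Q$. Then there are a $Q^{C_0}$-approximate group $P$ and an element $g$ such that
\begin{align*}
  |P|\leq Q^{C_0}(|A||B|)^{1/2}\quad\text{and}\quad |A\cap gP|\geq Q^{-C_0}|A|.
\end{align*}
\end{theorem}

The second is needed only for the algebraic part of Theorem~\ref{thm:positive}.

\begin{theorem}[{\cite[Theorem 1.6]{bgt}}]\label{thm:bgt}
For every $M$ there is an $M'$ such that every $M$-approximate group is covered by at most $M'$ left cosets of a finite-by-nilpotent subgroup.
\end{theorem}

\subsection{Balls in permutational wreath products}\label{sec:wreath}
Let $\Gamma$ be a group with a finite symmetric generating set $T\ni e$. A \emph{path of length $r$} is a sequence $\gamma_0=e,\gamma_1,\ldots,\gamma_r$ with $\gamma_{\tau-1}^{-1}\gamma_\tau\in T$ for all $\tau$. Suppose that $\Gamma$ acts on a finite set $X$ with a distinguished subset $O$. We say that the path \emph{collects} the points of $\bigcup_\tau\gamma_\tau O$. This set is an inverted orbit in the sense of Bartholdi and Erschler \cite{be}, who used such sets to estimate growth.

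Given $q\geq 2$, let $V=(\Z/q\Z)^X$, and let $\Phi\leq V$ be the subgroup of functions supported on $O$. In $V\rtimes\Gamma$ consider the symmetric set $S=\Phi T\Phi$.

\begin{claim}\label{clm:ball}
Let $r\geq 1$. An element $(v,\gamma)$ lies in $S^r$ if and only if some path of length $r$ ends at $\gamma$ and collects $\supp v$.
\end{claim}

\begin{proof}
The elements of $S^r$ are the products $\varphi_0t_1\varphi_1\cdots t_r\varphi_r$ with $\varphi_\tau\in\Phi$ and $t_\tau\in T$. Writing $\gamma_\tau=t_1\cdots t_\tau$, this product equals $(\sum_\tau\gamma_\tau\cdot\varphi_\tau,\gamma_r)$. Here $\gamma_\tau\cdot\varphi_\tau$ is an arbitrary function supported on $\gamma_\tau O$.
\end{proof}

\subsection{Lamplighter groups}\label{sec:lamp}
Given $N$, we consider two groups $\Gamma$. Their elements are pairs $(\lambda,x)$ of a lamp configuration $\lambda$ and a position $x\in\Z$. In the \emph{periodic case} $\lambda$ is a function $\Z/N\Z\to\F_2$. In the \emph{infinite case} it is a finitely supported function $\Z\to\F_2$. In both cases
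\begin{align*}
  (\lambda,x)(\lambda',x')=(\lambda+\lambda'(\cdot-x),\,x+x'),
\end{align*}
so that in the infinite case $\Gamma=(\Z/2\Z)\wr\Z$. We use the ten generators
\begin{align*}
  T=\{(\lambda,x)\,:\,|x|\leq 1,\ \supp\lambda\subseteq\{0,x\}\}.
\end{align*}
Thus each step of a path $(\lambda_\tau,x_\tau)$ changes the position by at most one, and may switch the lamps at the old and new positions.

We define $\bar\lambda\colon\Z/N\Z\to\F_2$ by $\bar\lambda=\lambda$ in the periodic case, and by $\bar\lambda(y)=\sum_{z\equiv y}\lambda(z)$ in the infinite case.

\section{Proofs}

We begin with the form of Neumann's lemma that we need. If $A$ lies in a subgroup $H$ and satisfies the hypothesis below, the conclusion shows that $H$ has index at most $k$; this is essentially the argument of \cite[\S 3.3]{gmt}. A related pigeonhole argument for approximate groups is used in \cite{tt}.

\begin{proposition}\label{prop:neumann}
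Let $m\geq k\geq 1$ be integers, let $\ell=\lfloor m/k\rfloor$, and let $A\subseteq G$ be a finite non-empty set with $|B_mA|\leq k|A|$. Then there is a set $F$ of size at most $k$ such that
\begin{align*}
  B_{i\ell}\subseteq F(AA^{-1})^i\quad\text{for all } i\geq 1.
\end{align*}
\end{proposition}

\begin{proof}
Let $F_0=\{e\}$. For $j=1,\ldots,k$, extend $F_{j-1}$ to a maximal set $F_j\subseteq B_{j\ell}$ for which the translates $fA$, $f\in F_j$, are pairwise disjoint. These translates lie in $B_mA$, so $|F_k|\leq k$. Hence $F_{j+1}=F_j$ for some $j<k$; call this set $F$.

By maximality, for every $g\in B_{(j+1)\ell}$ the set $gA$ meets $FA$. Therefore
\begin{align*}
  B_\ell F\subseteq B_{(j+1)\ell}\subseteq FAA^{-1}.
\end{align*}
By induction $B_{i\ell}F\subseteq F(AA^{-1})^i$, and the result follows since $e\in F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Let $m=\lceil n/2\rceil$, so that $|B_{n+m}|\leq K|B_n|$. Every $x\in B_n$ can be written as $x=yz$ with $y,z\in B_m$. For each $a\in B_n$, both $w=z^{-1}a$ and $xw=ya$ lie in $B_{n+m}$. So at least $|B_n|^2$ pairs $(x,w)\in B_n\times B_{n+m}$ have their product in $B_{n+m}$. By the Cauchy--Schwarz inequality,
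\begin{align*}
  E(B_n,B_{n+m})\geq\frac{|B_n|^4}{|B_{n+m}|}\geq K^{-5/2}\bigl(|B_n||B_{n+m}|\bigr)^{3/2}.
\end{align*}
Apply Theorem~\ref{thm:bsg}. With $M=K^{C_1}$ for an absolute constant $C_1$, we obtain an $M$-approximate group $P$ and a set $A=B_n\cap gP$ such that
\begin{align*}
  |P|\leq M|B_n|\quad\text{and}\quad |A|\geq |B_n|/M.
\end{align*}

Let $k=\lceil KM\rceil$. Then $|B_mA|\leq|B_{n+m}|\leq k|A|$, and $m\geq k$ if $C$ is large enough. Since $AA^{-1}\subseteq gP^2g^{-1}$, Proposition~\ref{prop:neumann} gives a set $F$ of size at most $k$ with
\begin{align}\label{eq:cover}
  B_{i\ell}\subseteq FgP^{2i}g^{-1}\quad\text{for all } i\geq 1,
\end{align}
where $\ell=\lfloor m/k\rfloor\geq n/(4k)$. Taking $i=12k$ yields $|B_{3n}|\leq kM^{24k}|B_n|$. This is at most $\exp(K^C)|B_n|$ for a suitable $C$.

For the second part, combine \eqref{eq:cover} for $i=1$ with Theorem~\ref{thm:bgt}. We find that $B_\ell$ is covered by $r$ left cosets of a finite-by-nilpotent subgroup $H$, where $r$ is bounded in terms of $K$. The Schreier graph of $G/H$ is connected, so $B_\ell$ meets at least $\min\{[G:H],\ell+1\}$ cosets. If $n\geq 4kr$ then $\ell\geq r$, and so $[G:H]\leq r$. Finally, a finitely generated finite-by-nilpotent group is virtually nilpotent.
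\end{proof}

\subsection{Patterns of lamps}
The rest of the paper proves Theorems~\ref{thm:sharp} and~\ref{thm:exp}. They correspond to the periodic and the infinite case of \S\ref{sec:lamp}, which we treat together.

Fix a multiple $b\geq 24$ of $12$. Let $L\geq 2$ be an integer, which will tend to infinity, and let $N=bL$. We define numbers $R,d,D$, a set $J\subseteq[R,N-R]$ and a pattern $\pi\in\F_2^J$ as follows.
\begin{itemize}
\item In the periodic case, $R=N/2-2L$, $d=D=N$, $J=[R,N-R]$ and $\pi=0$.
\item In the infinite case, $R=N/12$, $d=0$, $D=4R$, and $J$ is the union of the three intervals
\begin{align*}
  [R,R+4L],\quad [R+5L,N-R-5L],\quad [N-R-4L,N-R].
\end{align*}
The pattern $\pi$ is $0$ on the middle interval and $1$ on the other two.
\end{itemize}
The two radii that we will compare are
\begin{align}\label{eq:radii}
  n=D+23L\quad\text{and}\quad \rho=D+R-1.
\end{align}

In both cases $J$ consists of $p\leq 3$ intervals, each with more than $4L$ points, separated by gaps of exactly $L-1$ points. So $J+[0,L)$ is the interval $[R,N-R+L)$, whose size is
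\begin{align*}
  w=|J|+p(L-1)=N-2R+L.
\end{align*}
For $\mu\colon\Z/N\Z\to\F_2$ and $c\in\Z$, let
\begin{align*}
  u_c(\mu)=\bigl(\mu(c+z)+\pi(z)\bigr)_{z\in J}\in\F_2^J.
\end{align*}
This vector vanishes when $\mu$ shows the pattern $\pi$ on $c+J$. Requiring it to vanish for $L$ given consecutive values of $c$ prescribes $w$ lamps, consistently, and leaves the other $2R-L$ free.

To keep the number of generators bounded, we can afford to read only a bounded number of bits of each vector $u_c(\mu)$. Given a linear map $h\colon\F_2^J\to\F_2^\kappa$, call a residue $i\in\Z/L\Z$ \emph{bad} for $\mu$ if
\begin{align*}
  h(u_c(\mu))\neq 0\quad\text{for all } c\in(-R,R)\text{ with } c\equiv i \pmod L.
\end{align*}
Let $\beta(\mu)$ be the number of bad residues. The next proposition says that, for a good choice of $h$, configurations with few bad residues are not much more numerous than those that show the pattern at $L$ consecutive places. We choose $h$ at random, as in universal hashing \cite{cw} and in the construction of random convolutional codes.

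\begin{proposition}\label{prop:hash}
There are constants $\kappa$, $\Lambda$ and $0<\theta<1$, depending only on $b$, such that for every $L$ some linear map $h\colon\F_2^J\to\F_2^\kappa$ satisfies
\begin{align*}
  \sum_{\mu}\theta^{\beta(\mu)}\leq 2\Lambda N2^{2R-L}.
\end{align*}
\end{proposition}

\begin{proof}
Let $\Lambda=2^{2b^3}$ and $\theta=1/(4\Lambda)$, and choose $\kappa$ with $b2^{-\kappa}\leq\theta$. In this proof $c$ and $c'$ range over $(-R,R)$. Each residue modulo $L$ has at least one and at most $b$ representatives there.

Fix $\mu$ and write $u_c=u_c(\mu)$. We choose residues $i_1,i_2,\ldots$ greedily, by some fixed rule. Let $U_s$ be the span of the vectors $u_c$ with $c$ congruent to one of $i_1,\ldots,i_s$, and let $U_0=0$. We require that $u_c\notin U_s$ for all $c\equiv i_{s+1}$. Let $j(\mu)$ be the number of residues chosen when no further choice is possible.

Let $h$ be a uniformly random linear map. Its restriction to $U_s$ determines which of $i_1,\ldots,i_s$ are bad. Conditioned on this restriction, $h(u_c)$ is uniform for each $c\equiv i_{s+1}$, so $i_{s+1}$ is bad with probability at least $1-b2^{-\kappa}$. Hence
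\begin{align}\label{eq:expectation}
  \mathbb{E}\bigl[\theta^{\beta(\mu)}\bigr]\leq(\theta+b2^{-\kappa})^{j(\mu)}\leq(2\Lambda)^{-j(\mu)}.
\end{align}
We will show that for every $j\geq 0$,
\begin{align}\label{eq:count}
  |\{\mu\,:\,j(\mu)=j\}|\leq\Lambda^{j+1}N2^{N-w}.
\end{align}
Summing \eqref{eq:expectation} over $\mu$ then gives the required bound in expectation, and hence for some $h$.

Let $t=(b+1)(bj+1)$, so that $2^{bt}\leq\Lambda^{j+1}$. If $t>L$ then $w\leq N<bt$, and \eqref{eq:count} is trivial. So assume that $t\leq L$, and let $j(\mu)=j$. Call $c$ a \emph{pivot} if $u_c$ is a sum, possibly empty, of vectors $u_{c'}$ with $c-t<c'<c$.

We claim that any $t$ consecutive residues include the residue of a pivot. Since the greedy procedure has stopped, each of these residues has a representative $c$ with $u_c\in U_j$. These $t$ representatives lie in a union of at most $b+1$ intervals of $t$ points each, so one interval contains at least $bj+1$ of them. As $\dim U_j\leq bj$, their vectors satisfy a non-trivial linear relation. The largest $c$ that appears in it is a pivot.

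It follows that the smallest and the largest pivot, $c$ and $c+s$, satisfy $s\geq L-t$. Fix $c$, $s$ and the two relations that make $c$ and $c+s$ pivots; there are at most $4^t$ choices for the relations. All the sets $c'+J$ lie in $[1,N-1]$. So the relations determine $\mu(y)$, for each $y\in(c+J)\cup(c+s+J)$, from $\mu(1),\ldots,\mu(y-1)$. They therefore have at most $2^{N-|J\cup(J+s)|}$ solutions $\mu$.

If $L-t\leq s\leq 4L$, then
\begin{align*}
  |J\cup(J+s)|\geq|J|+(p-1)\min\{s,L-1\}+s\geq w-2t+s-L.
\end{align*}
If $4L<s<N$, then $|J\cup(J+s)|\geq|J|+4L\geq w+L$. Summing over $s$ and over the at most $N$ values of $c$, we bound the left-hand side of \eqref{eq:count} by
\begin{align*}
  N4^t2^{N-w}\bigl(2^{3t+1}+N2^{-L}\bigr)\leq 2^{6t}N2^{N-w}.
\end{align*}
Here we used $N2^{-L}\leq b<t$. Since $b\geq 6$, this proves \eqref{eq:count}.
\end{proof}

\subsection{Tests on paths}
Fix $h$ as in Proposition~\ref{prop:hash}, and let $\Omega=\F_2^{\kappa+2}$. For $c\in\Z/3N\Z$ define a linear map $\Psi_c$ from lamp configurations to $\Omega$, and define $\omega\in\Omega$, by
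\begin{align*}
  \Psi_c(\lambda)&=\Bigl(h\bigl((\bar\lambda(c+z))_{z\in J}\bigr),\ \bar\lambda(c+R),\ \bar\lambda(c-R)\Bigr),\\
  \omega&=\bigl(h(\pi),\ \pi(R),\ \pi(N-R)\bigr).
\end{align*}
The value $\Psi_c(\lambda)$ depends only on the lamps in $c+J$ modulo $N$. If $u_c(\bar\lambda)=0$ then $\Psi_c(\lambda)=\omega$, and if $\Psi_c(\lambda)=\omega$ then $h(u_c(\bar\lambda))=0$.

We say that a path $(\lambda_\tau,x_\tau)$ in $\Gamma$ \emph{passes the test at $c$} if there are times $\tau,\tau'$, in either order, such that
\begin{align*}
  x_\tau\equiv c,\quad x_{\tau'}\equiv c+d \pmod{3N},\qquad \Psi_c(\lambda_\tau)+\Psi_c(\lambda_{\tau'})=\omega.
\end{align*}
It \emph{clears} a residue $i\in\Z/L\Z$ if it passes the test at some $c\equiv i\pmod L$.

\begin{claim}\label{clm:sound}
If a path of length $\rho$ ends at $(\lambda,x)$ and clears $i$, then $i$ is not bad for $\bar\lambda$.
\end{claim}

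\begin{proof}
Suppose that the path passes the test at $c\equiv i$, and let $\tau_1\leq\tau_2$ be the two times involved. We first show that $\tau_2-\tau_1\geq D$.

In the periodic case $\rho<2N$, so the two positions differ by exactly $N=D$. In the infinite case $\rho<N-R$, so the two positions are equal. The last two coordinates of $\omega$ are then $1$, so between $\tau_1$ and $\tau_2$ the path visits positions congruent to $x_{\tau_1}+R$ and to $x_{\tau_1}-R$ modulo $N$. Since $\rho<N-R$, it visits $x_{\tau_1}+R$ and $x_{\tau_1}-R$ themselves. Doing so and returning takes at least $4R=D$ steps.

The parts of the path before $\tau_1$ and after $\tau_2$ therefore have fewer than $R$ steps. Both $x_{\tau_1}$ and $x_{\tau_2}$ are congruent to $c$ modulo $N$, so these parts switch no lamp in $c+J$ modulo $N$. Hence $\Psi_c(\lambda_{\tau_1})=0$ and $\Psi_c(\lambda)=\Psi_c(\lambda_{\tau_2})=\omega$. The integer $c'=x_{\tau_1}$ thus lies in $(-R,R)$, is congruent to $i$ modulo $L$, and satisfies $h(u_{c'}(\bar\lambda))=0$.
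\end{proof}

\begin{claim}\label{clm:complete}
At least $L^22^{2R-L-1}$ elements of $\Gamma$ are endpoints of paths of length $n$ that clear every residue.
\end{claim}

\begin{proof}
For $c_0\in[0,L)$, consider the configurations $\mu\colon\Z/N\Z\to\F_2$ with
\begin{align*}
  u_c(\mu)=0\text{ for all } c\in[c_0,c_0+L),\qquad \mu(c_0+R-1)\neq\pi(R).
\end{align*}
There are $2^{2R-L-1}$ of them. Different values of $c_0$ give different configurations, since for $c_0<c_0'<L$ the first condition forces $\mu(c_0'+R-1)=\pi(R)$. For each such $\mu$ we describe $L$ paths with different final positions. Their final configuration $\lambda$ has $\bar\lambda=\mu$, and they pass the test at every $c\in[c_0,c_0+L)$. They have length at most $n$, which suffices since $e\in T$.

In the periodic case, walk straight from $0$ to any $x\in[N+2L,N+3L)$, switching each lamp of $\supp\mu$ once. For each $c\in[c_0,c_0+L)$ this path visits $c$ and $c+N$, and $\Psi_c(\lambda_\tau)=0=\omega$ at all times.

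In the infinite case $\mu$ vanishes on $c_0+[R+5L,N-R-4L)$, so $\mu=\bar\lambda$ for a configuration $\lambda$ supported in $[-R-4L,R+6L]$. Walk from $0$ to $R+6L$ without switching. Then walk to $-R-4L$, switching the lamps of $\supp\lambda$. Finally walk to any $x\in[2L,3L)$ without switching. This takes at most $4R+23L=n$ steps. Each $c\in[c_0,c_0+L)$ is visited once with the configuration $0$ and once with the configuration $\lambda$, and $\Psi_c(0)+\Psi_c(\lambda)=\omega$.
\end{proof}

\subsection{The groups}
We now express the tests in terms of an action of $\Gamma$, as in \S\ref{sec:wreath}. Let $M_0=2^{3b|\Omega|}$, which depends only on $b$.

\begin{claim}\label{clm:action}
There are an action of $\Gamma$ on a disjoint union $X=\bigsqcup_{i\in\Z/L\Z}X_i$ of sets of size $M_0$, and a subset $O\subseteq X_0$, such that a path collects all of $X_i$ if and only if it clears $i$.
\end{claim}

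\begin{proof}
Let $Y$ be the set of pairs $(c,E)$ with $c\in\Z/3N\Z$ and $E\subseteq\Omega$. The maps $\Psi_c$ are linear and satisfy $\Psi_{c+x}(\lambda(\cdot-x))=\Psi_c(\lambda)$. So the formula
\begin{align*}
  (\lambda,x)\cdot(c,E)=\bigl(c+x,\ E+\Psi_{c+x}(\lambda)\bigr)
\end{align*}
defines an action of $\Gamma$ on $Y$. Let
\begin{align*}
  O_Y=\{(0,E)\,:\,0\in E\}\cup\{(-d,E)\,:\,\omega\notin E\}.
\end{align*}
Its image under $(\lambda,x)$ is
\begin{align*}
  \{(x,E)\,:\,\Psi_x(\lambda)\in E\}\cup\{(x-d,E)\,:\,\Psi_{x-d}(\lambda)+\omega\notin E\}.
\end{align*}
Thus, with $O_Y$ as the distinguished subset, a path fails to collect $(c,E)$ exactly when $E$ is disjoint from the first and contains the second of the sets
\begin{align*}
  \{\Psi_c(\lambda_\tau)\,:\,x_\tau\equiv c\},\qquad \{\Psi_c(\lambda_{\tau'})+\omega\,:\,x_{\tau'}\equiv c+d\},
\end{align*}
where the congruences are modulo $3N$. Such an $E$ exists if and only if these two sets are disjoint, that is, if and only if the path fails the test at $c$.

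Let $X_i$ be the family of subsets of $Y$ that consist of exactly one pair $(c,E_c)$ for each of the $3b$ elements $c\equiv i\pmod L$ of $\Z/3N\Z$. Then $|X_i|=M_0$, and $\Gamma$ acts on the union $X$ of these families. Let $O$ consist of the members of $X$ that meet $O_Y$. Since $L$ divides $d$, we have $O\subseteq X_0$. A path collects a member of $X$ if and only if it collects one of its pairs. So it misses some member of $X_i$ if and only if it fails the test at every $c\equiv i$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sharp} and~\ref{thm:exp}]
By \eqref{eq:radii}, the ratio $\rho/n$ is at least
\begin{align*}
  \frac{3b/2-3}{b+23}\quad\text{and}\quad\frac{5b/12-1}{b/3+23}
\end{align*}
in the periodic and the infinite case, respectively. These tend to $3/2$ and $5/4$ as $b\to\infty$. So we can fix $b$ such that $\lceil\alpha n\rceil\leq\rho$ for every $L$.

Take $X$ and $O$ from Claim~\ref{clm:action}, let $q=\lceil M_0/\theta\rceil$, and form $G=V\rtimes\Gamma$ and $S=\Phi T\Phi$ as in \S\ref{sec:wreath}. Then $|S|\leq 10q^{2M_0}$, a bound that does not depend on $L$.

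By Claims~\ref{clm:ball}, \ref{clm:complete} and~\ref{clm:action}, the set $B_n=S^n$ contains the whole fiber $V\times\{\gamma\}$ for at least $L^22^{2R-L-1}$ elements $\gamma\in\Gamma$. In particular $S$ generates $G$, and
\begin{align}\label{eq:lower}
  |B_n|\geq L^22^{2R-L-1}|V|.
\end{align}

Next we bound $|B_\rho|$. Fix $\gamma=(\lambda,x)$, and let $(v,\gamma)\in B_\rho$. By Claim~\ref{clm:ball}, some path of length $\rho$ ends at $\gamma$ and collects $\supp v$. If $i$ is bad for $\bar\lambda$, then by Claims~\ref{clm:sound} and~\ref{clm:action} this path misses a point of $X_i$, and $v$ vanishes at that point. So the restriction of $v$ to $X_i$ lies in one of $M_0$ fixed subgroups of index $q$. By the union bound, a uniformly random $v$ has this property with probability at most $M_0/q\leq\theta$, and these events are independent for different $i$. Hence $B_\rho$ contains at most $\theta^{\beta(\bar\lambda)}|V|$ elements of the fiber over $\gamma$.

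An element $(\lambda,x)\in T^\rho$ is determined by $\bar\lambda$ and $x$. In the infinite case this holds because $\supp\lambda\subseteq[-\rho,\rho]$ and $2\rho+1\leq N$. In both cases $x$ takes at most $2\rho+1\leq 3N$ values. So Proposition~\ref{prop:hash} gives
\begin{align}\label{eq:upper}
  |B_\rho|\leq 3N|V|\sum_\mu\theta^{\beta(\mu)}\leq 6\Lambda b^2L^22^{2R-L}|V|.
\end{align}
Comparing with \eqref{eq:lower}, we obtain $\cR_\alpha(n)\leq 12\Lambda b^2$.

Since $B_n$ contains a whole fiber, $|B_{2n}|\geq|V||T^n|$. A path of length $n$ can set $2R$ consecutive lamps arbitrarily, because $2R\leq\min\{n,N\}$, and so $|T^n|\geq 2^{2R}$. As $|B_n|\leq|B_\rho|$, it follows from \eqref{eq:upper} that
\begin{align*}
  \cR_2(n)\geq\frac{2^L}{6\Lambda b^2L^2}.
\end{align*}
The radius $n$ is a fixed multiple of $L$. So there is a constant $K$, depending only on $b$, for which the three inequalities of Theorem~\ref{thm:sharp} hold for all large $L$. The periodic case proves Theorem~\ref{thm:sharp}. In the infinite case $G$ surjects onto $\Gamma=(\Z/2\Z)\wr\Z$, which proves Theorem~\ref{thm:exp}.
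\end{proof}

\end{document}
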